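\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Iso}{Iso}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\oo}{\bar o}

\begin{document}

\title[Sensitive or Riemannian]{Sensitive or Riemannian: the structure of equicontinuous foliated spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 2020: 37B05, 37C85, 57R30, 22D05, 53C12.}
\thanks{Keywords: sensitivity, equicontinuity, foliated space, pseudogroup, Riemannian foliation, Hilbert's fifth problem, locally homogeneous space}

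\begin{abstract}
We prove that a minimal foliation of a closed manifold is either sensitive to initial conditions or topologically Riemannian. The same holds for every compact minimal foliated space that is locally connected and finite-dimensional. In particular, equicontinuous foliations with a dense leaf are topologically Riemannian; this was known under a quasi-analyticity hypothesis. With no assumption on the local topology, we show that every minimal, compactly generated, equicontinuous pseudogroup is an inverse limit of Riemannian pseudogroups. These results come from a Gleason--Yamabe theorem for partial isometries. It also implies that a locally homogeneous metric space is a manifold as soon as it is locally compact, locally connected and finite-dimensional.
\end{abstract}

\maketitle

\section{Introduction}

Two classical theorems describe a minimal homeomorphism of a compact metric space. By the Auslander--Yorke dichotomy~\cite{AY}, it is either sensitive to initial conditions or equicontinuous. By the theorem of Halmos and von Neumann~\cite{HvN}, in the second case it is conjugate to a translation of a compact abelian group. The absence of chaos therefore creates geometry: a minimal homeomorphism of a closed connected manifold is sensitive unless it is conjugate to a translation of a torus.

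Barral Lij\'o defined sensitivity for pseudogroups and foliated spaces, and carried the first of these theorems over to that setting.

\begin{theorem}[Barral Lij\'o~\cite{BL}]\label{t:BL}
A minimal, compactly generated pseudogroup on a Polish space is sensitive or equicontinuous. Hence so is every compact minimal foliated space.
\end{theorem}

The purpose of this paper is to supply the second theorem. The expected geometric models are the following.

\begin{definition}[cf.~\cite{AC10}]\label{d:riem}
A foliated space is \emph{Riemannian} if the space on which its holonomy pseudogroup acts admits a structure of smooth Riemannian manifold, compatible with its topology, for which all holonomy maps are local isometries.
\end{definition}

This is a topological property. For a smooth foliation, the smooth structure in the definition may differ from the given one. That freedom is necessary, because a smooth minimal diffeomorphism of the circle need not be smoothly conjugate to a rotation.

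In his appendix to Molino's book, Ghys~\cite{Ghys} proposed to regard equicontinuous foliations as ``qualitative Riemannian foliations'' and to extend the Riemannian theory to them. The case of codimension one goes back to Sacksteder~\cite{Sacksteder}. Kellum~\cite{Kellum} studied uniformly quasi-isometric foliations, and Tarquini~\cite{Tarquini} treated transversely conformal ones. The most general result that we know of is due to \'Alvarez L\'opez and Candel. Recall that a pseudogroup on a locally connected space is \emph{quasi-analytic} if an element with connected domain is the identity whenever it is the identity on a non-empty open set.

\begin{theorem}[\'Alvarez L\'opez--Candel~\cite{AC10}]\label{t:AC}
A compact foliated space with a dense leaf is Riemannian if and only if it is locally connected, finite-dimensional and equicontinuous, and the closure of its holonomy pseudogroup is quasi-analytic.
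\end{theorem}

The last hypothesis turns the pseudogroup into a local group, to which the solution of Hilbert's fifth problem applies. A form of it also underlies the topological Molino theory of~\cite{AM}. It is not a dynamical condition, and Theorem~\ref{t:BL} does not provide it. On totally disconnected transversals its analogue can fail, as the wild solenoids of Hurder and Lukina show~\cite{HL}. Our first result removes this hypothesis.

\begin{theorem}\label{t:main}
Let $X$ be a compact minimal foliated space that is locally connected and finite-dimensional, for instance a closed manifold with a minimal $C^0$ foliation. The following are equivalent:
\begin{enumerate}[(i)]
\item $X$ is not sensitive to initial conditions;
\item $X$ is equicontinuous;
\item $X$ is Riemannian.
\end{enumerate}
For the equivalence of \textup{(ii)} and \textup{(iii)}, minimality can be replaced by the existence of one dense leaf.
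\end{theorem}

Riemannian foliations are rigid enough that the topology of the ambient space can now force sensitivity.

\begin{corollary}\label{c:simply}
On a closed simply connected manifold, every minimal foliation with more than one leaf is sensitive to initial conditions.
\end{corollary}

Such foliations exist, for example on $\mathbb S^5$~\cite{Meigniez}.

Minimal translation flows on solenoids and on the infinite torus show that Theorem~\ref{t:main} needs both of its topological assumptions. These flows are inverse limits of Riemannian ones. Our second result says that, transversally, this is what always happens.

\begin{definition}\label{d:tower}
A \emph{Riemannian tower} on a space $T$ is a sequence of locally trivial bundles $\pi_j\colon T\to Y_j$, $j\geq1$, over Riemannian manifolds, such that
\begin{enumerate}[(i)]
\item the fibers are homogeneous spaces of compact groups,
\item each fiber of $\pi_{j+1}$ lies in a fiber of $\pi_j$, and
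\item the maps $\pi_j$ separate the points of $T$.
\end{enumerate}
Thus $T=\varprojlim Y_j$. A homeomorphism $g$ between open subsets of $T$ \emph{descends} to the tower if its domain and image are unions of fibers of $\pi_1$ and, for each $j$, there is a Riemannian isometry $g_j$ between open subsets of $Y_j$ with $\pi_jg=g_j\pi_j$.
\end{definition}

\begin{theorem}\label{t:limit}
Let $\cG$ be a minimal, compactly generated and equicontinuous pseudogroup on a Polish space $Z$. Every point of $Z$ has an open neighborhood $T$ with a Riemannian tower such that $\cG|_T$, which is equivalent to $\cG$, is generated by maps that descend to the tower. If $Z$ is finite-dimensional then, for large $j$, the fibers of $\pi_j$ are all points or all Cantor sets.
\end{theorem}

The theorem covers the wild case, and it confines wild behavior to arbitrarily small compact fibers. For totally disconnected $Z$ the manifolds $Y_j$ are discrete, and one recovers the invariant clopen partitions familiar from~\cite{CH}. Applied to the leaf closures of a foliation that is not minimal, it gives a topological form of one of Molino's theorems.

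\begin{corollary}\label{c:closures}
Consider an equicontinuous $C^0$ foliation of codimension $q$ on a closed manifold. Its leaf closures partition the manifold. Each of them is either a topological manifold on which the foliation is Riemannian, or locally the product of a Euclidean space and a Cantor set. The second case does not occur if the Hilbert--Smith conjecture holds in dimension $q$, in particular if $q\leq3$.
\end{corollary}

Some input of this kind is unavoidable here: an effective action of the $p$-adic integers on a closed manifold would suspend to an equicontinuous foliation with a solenoid as a leaf closure. None of our other results uses the Hilbert--Smith conjecture.

Behind these statements lies a theorem on metric spaces. A \emph{partial isometry} of a metric space is a distance-preserving bijection between two of its open subsets. The space is \emph{locally homogeneous} if any point can be sent to any other by a partial isometry.

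\begin{theorem}\label{t:metric}
Let $Z$ be a locally compact, locally homogeneous metric space. Suppose that $Z$ is locally connected and finite-dimensional, or that it is locally contractible. Then $Z$ admits a structure of smooth Riemannian manifold, compatible with its topology, for which every partial isometry of $Z$ is a Riemannian isometry.
\end{theorem}

When the global isometry group is transitive, the manifold structure is a classical consequence of the solution of Hilbert's fifth problem~\cite{MZ,HK}. In the local setting, Lebedeva and Nepechiy~\cite{LN} proved that locally homogeneous $C^0$-Riemannian manifolds are smooth; see also~\cite{Pediconi}. Theorem~\ref{t:metric} assumes neither that $Z$ is a manifold nor any regularity of the distance.

The difficulty is that partial isometries do not form a local group. Domains shrink under composition, and a partial isometry may have no extension to a larger ball, or many. We get around this by reversing the usual order of the argument. In Section~\ref{s:trapping} we prove Yamabe's theorem on the trapping of small subgroups directly on the space $Z$, before any local group is available. The proof adapts the convolution estimate of Gleason~\cite{Gleason52} and the limiting argument of Yamabe~\cite{Yamabe}, as presented by Tao~\cite[Ch.~5]{Tao}. In Section~\ref{s:quotient} we use trapping at two different scales to construct a quotient of $Z$ whose isotropy groups are Lie groups. Chains of compact Lie groups are countable, so in this quotient extensions exist and are unique over suitable intervals of radii. That produces a local group (Section~\ref{s:localgroup}), and only then do we invoke the known structure theory. Theorems~\ref{t:limit} and~\ref{t:metric} are proved in Section~\ref{s:main}, and the results on foliated spaces in Section~\ref{s:foliated}.

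\section{Preliminaries}

\subsection{Metric spaces}
For a point or subset $A$ of a metric space $(Z,d)$, write $B(A,r)=\{z\mid d(z,A)<r\}$. Partial maps are composed on the largest possible domain. Dimension means covering dimension.

\begin{definition}
A partial isometry $g$ has \emph{reach $r$ at $x$} if $B(x,r)\subset\dom g$ and $B(gx,r)\subset\im g$.
\end{definition}

In that case $g$ maps $B(x,r)$ onto $B(gx,r)$, the inverse $g^{-1}$ has reach $r$ at $gx$, and $g$ has reach $r-d(x,y)$ at each $y\in B(x,r)$. If moreover $h$ has reach $r$ at $gx$, then $hg$ has reach $r$ at $x$. We use these remarks without comment.

\begin{lemma}\label{l:limits}
Let $g_1,g_2,\dots$ have reach $r$ at $x$, and suppose that $B(x,r)$ and all the balls $B(g_ix,r)$ lie in one compact set. Along any ultrafilter, and also along some subsequence, the maps $g_i$ converge uniformly on $B(x,r)$ to a partial isometry with reach $r$ at $x$.
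\end{lemma}
\begin{proof}
The Arzel\`a--Ascoli theorem gives a distance-preserving limit $g$. If $z\in B(gx,r)$, then the points $g_i^{-1}z$ eventually lie in a compact subset of $B(x,r)$, and $g$ sends any of their limit points to $z$.
\end{proof}

If $F$ is compact and $B(F,r)$ is relatively compact, let $\Iso(F,r)$ be the group of isometries of $B(F,r)$ onto itself that preserve $F$. Spaces of maps always carry the uniform topology. The group $\Iso(F,r)$ is compact and metrizable, being the stabilizer of $F$ in the isometry group of the closure of $B(F,r)$.

\begin{lemma}\label{l:uniform}
Let $Z$ be locally compact and locally homogeneous, and let $o\in Z$. For all small $R>0$ and all $x\in B(o,R)$, some partial isometry with reach $R$ at $o$ sends $o$ to $x$.
\end{lemma}
\begin{proof}
Let $C$ be a compact neighborhood of $o$. Let $C_k$ be the set of points $go\in C$, where $g$ has reach $1/k$ at $o$. These sets increase to $C$, and they are closed for large $k$ by Lemma~\ref{l:limits}. By Baire's theorem, some $C_k$ has an interior point. Choose $h$ with reach $2r>0$ at $o$ and $B(ho,r)\subset C_k$. Given $x\in B(o,r)$, take $g$ with reach $1/k$ at $o$ and $go=hx$. Then $h^{-1}g$ sends $o$ to $x$ and has reach $\min\{r,1/k\}$ at $o$.
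\end{proof}

\begin{lemma}\label{l:measure}
A locally compact, locally homogeneous metric space carries a Radon measure $\mu$ of full support that is preserved by all partial isometries.
\end{lemma}
\begin{proof}
This is the classical construction of Haar and Banach. For a compact set $C$, let $n_i(C)$ be the least number of subsets of diameter at most $1/i$ that cover it. If $C'$ is compact with non-empty interior, then $C$ is a finite union of sets isometric to subsets of $C'$, so $n_i(C)/n_i(C')$ is bounded. Fix such a set $C'$, and let $\lambda(C)$ be the limit of these ratios along a non-principal ultrafilter. The function $\lambda$ is finite, monotone, subadditive, additive on disjoint compact sets, and positive on sets with interior. By~\cite[\S53]{Halmos}, there is a Radon measure with $\mu(V)=\sup_{C\subset V}\lambda(C)$ for open $V$. It is invariant because $\lambda(C)$ depends only on the isometry class of $C$.
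\end{proof}

\subsection{Compact groups and local groups}
By the Peter--Weyl theorem, a compact metrizable group has a decreasing sequence of closed normal subgroups with Lie quotients and trivial intersection. These subgroups eventually lie in any given neighborhood of the identity. We also recall that a locally compact extension of a Lie group by a Lie group is a Lie group~\cite{MZ}.

\begin{lemma}\label{l:chain}
Every chain of closed subgroups of a compact Lie group is countable.
\end{lemma}
\begin{proof}
Two nested closed subgroups with the same dimension and the same number of components are equal.
\end{proof}

\begin{lemma}\label{l:section}
Suppose that a compact metrizable group $K$ acts freely on a compact metrizable space $P$, and that $D=P/K$ is a closed disk. Then $P\to D$ has a continuous section.
\end{lemma}
\begin{proof}
Take a Peter--Weyl sequence $K=K_0\supset K_1\supset\cdots$. The map $P/K_{i+1}\to P/K_i$ is the orbit map of a free action of the compact Lie group $K_i/K_{i+1}$, hence a principal bundle~\cite{Gleason50}. So every map $D\to P/K_i$ lifts to $P/K_{i+1}$. Lift the identity of $D$ successively, and use $P=\varprojlim P/K_i$.
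\end{proof}

A \emph{local group} is a Hausdorff space $G$ with an element $1$, a continuous product defined on an open neighborhood of $(\{1\}\times G)\cup(G\times\{1\})$, and a continuous inversion defined near $1$, which satisfy the group laws wherever all terms are defined~\cite{Goldbring}. Van den Dries and Goldbring~\cite{DG}, building on~\cite{Goldbring}, proved that every locally compact local group is locally isomorphic to a topological group. The Gleason--Yamabe theorem~\cite{Yamabe,Tao} states that every neighborhood of the identity in a locally compact group contains a compact subgroup that is normal in an open subgroup, with Lie quotient. Together with the fact on extensions above, they give the following criterion.

\begin{theorem}\label{t:H5}
Let $G$ be a locally compact local group. If all compact subgroups in some neighborhood of $1$ are Lie groups, then $G$ is locally isomorphic to a Lie group.
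\end{theorem}

\subsection{Pseudogroups and foliated spaces}
We use the conventions of~\cite[\S\S2--3]{BL}. A \emph{pseudo$*$group} on a Polish space $Z$ is a family $\cS$ of homeomorphisms between open sets that contains the identity and is stable under composition, inversion and restriction. It \emph{generates} the pseudogroup $\cG$ of all homeomorphisms between open sets that belong to $\cS$ locally. The pseudogroup is \emph{minimal} if all its orbits are dense.

We call $\cG$ \emph{equicontinuous} if, for some generating pseudo$*$group $\cS$ and some compatible metric $d_0$, every $\epsilon>0$ admits a $\delta>0$ such that
\[
d_0(x,y)<\delta\ \Longrightarrow\ d_0(sx,sy)<\epsilon\qquad(s\in\cS,\ x,y\in\dom s).
\]
This is the strong equicontinuity of~\cite{AC09,AC10}. We call $\cG$ \emph{sensitive} if, for all $\cS$ and $d_0$, there is $c>0$ such that every $x$ is a limit of points $y$ with $d_0(sx,sy)\geq c$ for some $s\in\cS$. The two properties exclude each other.

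The pseudogroup is \emph{compactly generated} if there are a relatively compact open set $U$ meeting all orbits, and a finite symmetric set $E$ generating $\cG|_U$, such that each $f\in E$ has an extension $\tilde f\in\cG$ with $\overline{\dom f}\subset\dom\tilde f$. Then $Z$ is locally compact, and $U$ can be chosen to contain any given point~\cite[\S2.4]{BL}.

A foliated space has charts $U_i\cong\mathbb R^n\times Z_i$, and the transverse coordinate changes generate its holonomy pseudogroup on $Z=\bigsqcup Z_i$. The foliated space is called minimal, equicontinuous or sensitive when this pseudogroup is. The holonomy pseudogroup of a compact foliated space is compactly generated.

The next lemma reduces our problem to metric geometry. Chain metrics like the one in its proof appear in~\cite{AC09,BL}.

\begin{lemma}\label{l:isometrize}
Let $\cG$ be a compactly generated, equicontinuous pseudogroup on $Z$. Let $o\in Z$, and let $Z_o$ be the closure of its orbit. There are a compatible metric $d$, an open neighborhood $U$ of $o$ meeting all orbits, and $R>0$ such that $B(U,R)$ is relatively compact and:
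\begin{enumerate}[(i)]
\item every element of $\cG$ is locally a partial isometry;
\item every germ of $\cG|_U$ at a point $x$ is the germ of a partial isometry in $\cG$ with reach $R$ at $x$;
\item for every $x\in Z_o\cap U$, some partial isometry with reach $R$ at $o$ sends $o$ to $x$ and $Z_o\cap B(o,R)$ onto $Z_o\cap B(x,R)$.
\end{enumerate}
Moreover, $Z_o$ is minimal and $(Z_o,d)$ is locally homogeneous.
\end{lemma}
\begin{proof}
Take $\cS$ and $d_0$ as in the definition of equicontinuity, with $d_0\leq1$. Put
\[
d_1(x,y)=\sup\{d_0(sx,sy)\mid s\in\cS,\ x,y\in\dom s\},\qquad
d(x,y)=\inf\sum_{k=1}^n d_1(x_{k-1},x_k),
\]
where the infimum runs over all finite sequences from $x$ to $y$. The function $d_1$ is $\cS$-invariant, and $d_0\leq d\leq d_1$. So $d$ is a metric, and it is compatible by equicontinuity. Suppose that $B(z,3r)\subset\dom s$ and $x,y\in B(z,r)$. Sequences that nearly realize $d(x,y)$ stay in $B(z,3r)$, so $d(sx,sy)\leq d(x,y)$. The same applies to $s^{-1}$, which proves~(i).

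Take $U\ni o$ and $E$ as in the definition of compact generation. By~(i) and the compactness of the sets $\overline{\dom f}$, for small $R$ every $\tilde f$ maps $B(x,R)$ isometrically onto $B(fx,R)$ whenever $x\in\dom f$. Composing these restrictions gives~(ii).

Given $x\in Z_o\cap U$, part~(ii) provides partial isometries $g_i\in\cG$ with reach $R$ at $o$ and $g_io\to x$. Since $Z_o$ is closed and invariant, a limit of the $g_i$ satisfies~(iii). We also have $g_i^{-1}x\to o$. As every orbit meets $U$, the last assertion follows.
\end{proof}

\section{Pseudogroup dynamics}

Until Section~\ref{s:main}, $Z$ is a locally compact, locally homogeneous metric space with a base point $o$.

\subsection{Trapping of small isometries}\label{s:trapping}

\begin{definition}
A partial isometry $q$ is \emph{$(R,\epsilon)$-small at $x$} if every power $q^k$, $k\in\mathbb Z$, is defined on $B(x,R)$ and moves each point of this ball by at most $\epsilon$.
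\end{definition}

Such a map has reach $R-\epsilon$ at $x$. The definition controls only the powers of a single map. The next result controls products of different maps, of any length.

\begin{proposition}\label{p:trap}
For all $R,\rho>0$ there is $\epsilon>0$ such that every finite product of partial isometries that are $(R,\epsilon)$-small at $o$ is defined at $o$ and sends it into $B(o,\rho)$.
\end{proposition}
\begin{proof}
Decreasing $\rho$ or $R$ strengthens the statement, so we may assume that $R=20\rho$ and that $B(o,R)$ is relatively compact. Suppose that the conclusion fails for a sequence $\epsilon_i\to0$ with $\epsilon_i<\rho$. Let $Q_i$ be the set of partial isometries that are $(R,\epsilon_i)$-small at $o$. It is symmetric and contains the identity. Let $A_i(n)$ be the set of points $wo$, where $w$ is a product of $n$ elements of $Q_i$ that is defined at $o$.

As long as the partial products keep $o$ in $B(o,\rho)$, the next one is defined at $o$. So there is a least $n_i$ with $A_i(n_i)\not\subset B(o,\rho)$. For $1\leq n\leq n_i$, every point of $A_i(n)$ is within $\epsilon_i$ of $A_i(n-1)$. In particular, $A_i(n_i)\subset B(o,\rho+\epsilon_i)$.

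\begin{claim}\label{c:stall}
Let $0<\sigma<\rho$ and $M\geq1$. For all large $i$ and all $1\leq n\leq n_i$, every product of at most $Mn$ elements of $Q_i$ is defined at $o$ and sends it into $B(A_i(n),2\sigma)\subset B(o,4\rho)$.
\end{claim}

The open sets $V_k=B(A_i(k),\sigma)$, $0\leq k\leq n$, increase with $k$ and lie in $B(o,3\rho)$. For $q\in Q_i$ and $k<n$, we have $q^{\pm1}V_k\subset V_{k+1}$. Hence the function $\psi=\frac1n\sum_{k=0}^{n-1}\mathbf 1_{V_k}$ satisfies
\begin{equation}\label{e:psi}
|\psi(qy)-\psi(y)|\leq 1/n\qquad(q\in Q_i,\ y\in B(o,R)).
\end{equation}
With $\mu$ as in Lemma~\ref{l:measure}, define
\[
\phi(z)=c\int\psi(y)\,(\sigma-d(y,z))_+\,d\mu(y),\qquad
c^{-1}=\int(\sigma-d(y,o))_+\,d\mu(y).
\]
The function $\phi$ is bounded, $\phi(o)=1$, and $\phi$ vanishes outside $B(A_i(n),2\sigma)$.

Fix $q\in Q_i$. For $z\in B(o,5\rho)$, the map $q$ sends $B(z,\sigma)$ onto $B(qz,\sigma)$ and preserves $\mu$. Therefore
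\[
\Delta(z):=\phi(qz)-\phi(z)=c\int_{B(o,6\rho)}\bigl(\psi(qy)-\psi(y)\bigr)(\sigma-d(y,z))_+\,d\mu(y).
\]
By~\eqref{e:psi}, $\Delta$ is $(C/n)$-Lipschitz on $B(o,5\rho)$, where $C=c\,\mu(B(o,6\rho))$ does not depend on $i$, $n$ or $q$. If $z\in B(o,4\rho)$, all the points $q^kz$ are within $\epsilon_i$ of $z$, and the sums
\[
\sum_{k=0}^{l-1}\Delta(q^kz)=\phi(q^lz)-\phi(z)
\]
are bounded. Dividing by $l$ and letting $l\to\infty$, we obtain
\[
|\phi(qz)-\phi(z)|\leq C\epsilon_i/n\qquad(q\in Q_i,\ z\in B(o,4\rho)).
\]
Suppose that $MC\epsilon_i<1$. Induction on $l\leq Mn$ shows that a product $w$ of $l$ elements of $Q_i$ is defined at $o$ and satisfies $\phi(wo)\geq1-lC\epsilon_i/n>0$. This proves Claim~\ref{c:stall}.

We now take limits along a fixed non-principal ultrafilter. For a sequence $\mathbf m=(m_i)$ with $1\leq m_i\leq n_i$, let $F_{\mathbf m}$ be the Hausdorff limit of the closures of the sets $A_i(m_i)$. It lies within distance $\rho$ of $o$. Consider all sequences $(w_i)$ such that, for some $M$, each $w_i$ is a product of at most $Mm_i$ elements of $Q_i$. For large $i$, the partial products of $w_i$ keep $o$ in $B(o,4\rho)$ by Claim~\ref{c:stall}, so $w_i$ has reach $15\rho$ at $o$. Let $\Gamma_{\mathbf m}$ be the set of limits of these sequences on $B(o,15\rho)$, as given by Lemma~\ref{l:limits}. Since $\sigma$ is arbitrary in Claim~\ref{c:stall},
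\[
\Gamma_{\mathbf m}\,o=F_{\mathbf m}.
\]
Our family of sequences is closed under termwise products and inverses, and these operations commute with limits on $B(o,14\rho)$. Put $F=F_{\mathbf n}$, where $\mathbf n=(n_i)$. It follows that $\Gamma_{\mathbf n}$ preserves $F$, and that each $\Gamma_{\mathbf m}\subset\Gamma_{\mathbf n}$ restricts to a subgroup of the compact group $H=\Iso(F,\rho)$. The closure $H_{\mathbf m}$ of this subgroup increases with $\mathbf m$, and $H_{\mathbf m}o=F_{\mathbf m}$.

Choose a closed normal subgroup $N$ of $H$ such that $H/N$ is a Lie group and $No\subset B(o,\rho/2)$. The function $f(z)=d(z,No)$ is $N$-invariant on $F$. For $0<t<\rho/2$, let $m_i(t)$ be the least $n$ with $\sup_{A_i(n)}f\geq t$. Then $1\leq m_i(t)\leq n_i$, and the supremum of $f$ on $A_i(m_i(t))$ is at most $t+\epsilon_i$. Consequently
\[
t=\max_{F_{\mathbf m(t)}}f=\max\{f(ho)\mid h\in NH_{\mathbf m(t)}\}.
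\]
So the closed subgroups $NH_{\mathbf m(t)}/N$ of $H/N$ are pairwise distinct. They form a chain, which contradicts Lemma~\ref{l:chain}.
\end{proof}

\subsection{Quotients with Lie isotropy}\label{s:quotient}
By Lemma~\ref{l:uniform}, after multiplying $d$ by any sufficiently large constant we have:
\begin{equation}\label{e:normal}
\parbox{0.82\textwidth}{$B(o,200)$ is relatively compact, and every $x\in B(o,100)$ is the image of $o$ under a partial isometry with reach $100$ at $o$.}
\end{equation}
Conjugating by these maps, we see that for $R\leq10$ Proposition~\ref{p:trap} holds at all points of $B(o,100)$ with a common $\epsilon$.

Apply Proposition~\ref{p:trap} with $R=10$ and $\rho=1$, and call the resulting constant $\epsilon_0$. Let $F_0$ be the closure of the orbit of $o$ under products of maps that are $(10,\epsilon_0)$-small at $o$. These maps preserve $F_0$, which lies within distance $1$ of $o$. With $L=\Iso(F_0,5)$, it follows that
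\begin{equation}\label{e:L}
\text{every map that is $(10,\epsilon_0)$-small at $o$ restricts to an element of $L$.}
\end{equation}

Next, let $0<\delta\leq1/10$. Let $\epsilon\leq\delta$ be given by Proposition~\ref{p:trap} for $R=1$ and $\rho=\delta$. Choose a closed normal subgroup $N$ of $L$ such that $L/N$ is a Lie group and the elements of $N$ move all points by at most $\epsilon$. We are going to collapse the orbits of $N$ and of all its conjugates.

A \emph{link} is a set $\{pa,pna\}$, where $a\in B(o,1)$, $n\in N$, and $p$ is a partial isometry with reach $4$ at $o$. A \emph{string} is a finite sequence of points in which any two consecutive terms form a link. For $x\in B(o,50)$, the \emph{class} $[x]$ is the closure of the set of endpoints of strings that start at $x$.

\begin{lemma}\label{l:classes}
Let $x\in B(o,50)$.
\begin{enumerate}[(i)]
\item The class $[x]$ is compact, contains $x$, and lies within distance $\delta$ of $x$.
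\item If $g$ has reach $7$ at $x$ and $gx\in B(o,50)$, then $g[x]=[gx]$.
\item The map $x\mapsto[x]$ is continuous for the Hausdorff distance.
\item If $x\in B(o,49)$ and $y\in[x]$, then $[y]=[x]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a link $\{pa,pna\}$, the map $q=pnp^{-1}$ sends $pa$ to $pna$. It is $(2,\epsilon)$-small at $pa$, because $p^{-1}$ sends $B(pa,2)$ into $B(o,3)$, and the $N$-orbits of points of $B(o,3)$ stay in $B(o,4)$. If the link meets $B(x,\delta)$, then $d(pa,x)<1$, so $q^{\pm1}$ is $(1,\epsilon)$-small at $x$. By induction on the length and the choice of $\epsilon$, every string starting at $x$ stays in $B(x,\delta)$. This proves~(i).

For a link in such a string, $d(po,x)<2$. If $g$ has reach $7$ at $x$, then $gp$ has reach $4$ at $o$, so $g$ carries the string to a string. The same holds for $g^{-1}$, and (ii) follows.

Let $x_i\to x$. By~\eqref{e:normal}, there are maps $g_i$ with reach $7$ at $x$ and $g_ix=x_i$. Every subsequence has a further subsequence that converges to some $g$ with reach $7$ at $x$ and $gx=x$. Along it, $[x_i]=g_i[x]\to g[x]=[x]$. This proves~(iii). Finally, (iv) is clear if $y$ is the endpoint of a string from $x$, and it follows in general from~(iii).
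\end{proof}

Let $Y=\{[x]\mid x\in B(o,40)\}$, with the Hausdorff distance, also denoted by $d$. Let $\pi(x)=[x]$ be the projection onto $Y$ from the union of these classes, and put $\oo=\pi(o)$. By Lemma~\ref{l:classes}, the domain of $\pi$ is open, $\pi$ is continuous, and
\begin{equation}\label{e:close}
|d(\pi x,\pi x')-d(x,x')|\leq2\delta.
\end{equation}
The map $\pi$ is open, since a class close to $[x]$ contains a point close to $x$. For a point or subset $A$ of $Y$, put $W(A,r)=\pi^{-1}(B(A,r))$. All the sets of this form that we use lie in $B(o,15)$.

A partial isometry $g$ of $Z$ is \emph{fibered} if its domain and image are unions of classes and it maps each class onto a class. It then induces a partial isometry $\bar g$ of $Y$. For $r\leq12$, let $P_r(y,y')$ be the set of fibered isometries from $W(y,r)$ onto $W(y',r)$ with $\bar gy=y'$. These sets have the following properties.
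\begin{enumerate}[(P1)]
\item If $g\in P_r(y,y')$ and $d(y,z)\leq r-r'$, then $g$ restricts to an element of $P_{r'}(z,\bar gz)$.
\item If $g$ has reach $20$ at $x$ and $x,gx\in B(o,2)$, then $g$ restricts to an element of $P_{12}(\pi x,\pi gx)$. In particular, $P_{12}(\oo,y)\neq\emptyset$ for all $y\in B(\oo,1)$.
\item For $t<1$, the union of the sets $P_r(\oo,y)$ with $d(\oo,y)\leq t$ is compact.
\end{enumerate}
Indeed, (P1) is immediate, and (P2) follows from Lemma~\ref{l:classes}(ii) and~\eqref{e:close}. Property (P3) is proved like Lemma~\ref{l:limits}; a limit of fibered maps sends classes onto classes because $\pi$ is continuous.

For a compact set $A$ with $\oo\in A\subset B(\oo,1)$, let $K(A)$ be the group of fibered isometries of $W(A,11)$ onto itself that preserve $\pi^{-1}(A)$. It is compact for the same reason.

\begin{lemma}\label{l:lie}
If $B(A,s)\subset B(\oo,1/2)$, then the group of isometries of $B(A,s)$ induced by $K(A)$ is a compact Lie group.
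\end{lemma}
\begin{proof}
Choose a closed normal subgroup $N'$ of $K(A)$, with Lie quotient, whose elements move all points by at most $\epsilon_0$. Since $W(A,11)\supset B(o,10)$, these elements are $(10,\epsilon_0)$-small at $o$. By~\eqref{e:L}, restriction gives a continuous homomorphism $N'\to L/N$. Let $N''$ be its kernel, so that $N'/N''$ is a Lie group.

If $n\in N''$ and $a\in B(o,1)$, then $\{a,na\}$ is a link. So $N''$ acts trivially on $B(\oo,1/2)$. The group of isometries of $B(A,s)$ induced by $N'$ is therefore a quotient of $N'/N''$. It is normal in the group induced by $K(A)$, and the quotient is an image of $K(A)/N'$. Both are Lie groups, and the lemma follows.
\end{proof}

\subsection{The local group}\label{s:localgroup}

\begin{proposition}\label{p:manifold}
The ball $B(\oo,1)\subset Y$ has a structure of Riemannian manifold such that, for all $y,y'$ in it and all $f\in P_{12}(y,y')$, the map $\bar f$ is a Riemannian isometry near $y$. Over this ball, $\pi$ is a locally trivial bundle whose fiber is a homogeneous space of a compact group.
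\end{proposition}
\begin{proof}
Let $\Lambda$ be the group of isometries of $B(\oo,1/2)$ induced by $K(\{\oo\})$. It is a compact Lie group by Lemma~\ref{l:lie}. For $11<r<12$, let $\Lambda_r\subset\Lambda$ be the image of $P_r(\oo,\oo)$. For $0<s<1/2$, let $\Lambda^s\subset\Lambda$ be the pointwise stabilizer of $B(\oo,s)$. Both families are chains of closed subgroups. By Lemma~\ref{l:chain}, there are $r_1<r_2$ and $s_1<s_2$ with
\[
\Lambda_{r_1}=\Lambda_{r_2},\qquad\Lambda^{s_1}=\Lambda^{s_2}.
\]
Fix $\eta>0$ with $4\eta<\min\{r_2-r_1,\,s_2-s_1,\,s_1\}$, and set
\[
G=\bigl\{\,\bar g|_{B(\oo,s_2)}\bigm| g\in P_{r_2}(\oo,y),\ d(\oo,y)<2\eta\,\bigr\}.
\]
For $a\in G$, write $|a|=d(\oo,a\oo)$. By (P3), the sets $\{|a|\leq t\}$ with $t<2\eta$ are compact. So $G$ is locally compact.

\begin{claim}\label{c:extend}
(a) If $g\in P_{r_1}(\oo,y)$ and $d(\oo,y)<2\eta$, then $\bar g|_{B(\oo,s_2)}\in G$.

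(b) Two elements of $G$ that agree on $B(\oo,s_1)$ are equal.
\end{claim}

For (a), take $h\in P_{12}(\oo,y)$. Then $h^{-1}g\in P_{r_1}(\oo,\oo)$ has the same image in $\Lambda$ as some $k\in P_{r_2}(\oo,\oo)$. So $g$ and $hk\in P_{r_2}(\oo,y)$ induce the same map on $B(\oo,1/2)$. For (b), let the two elements be induced by $g,h\in P_{r_2}(\oo,y)$. The image of $h^{-1}g$ in $\Lambda$ lies in $\Lambda^{s_1}=\Lambda^{s_2}$. This proves Claim~\ref{c:extend}.

\begin{claim}\label{c:localgroup}
$G$ is a local group, with $ab$ defined when $|a|+|b|<2\eta$, and
\begin{equation}\label{e:action}
(ab)(y)=a(b(y))\qquad\text{for } y\in B(\oo,s_2-2\eta).
\end{equation}
\end{claim}

Let $a$ and $b$ be induced by $g$ and $h$. By (P1), $gh$ restricts to an element of $P_{r_1}(\oo,a(b\oo))$. By Claim~\ref{c:extend}(a), it induces an element $ab\in G$, which satisfies~\eqref{e:action}. By Claim~\ref{c:extend}(b), this element does not depend on $g$ and $h$. Similarly, $g^{-1}$ induces an element $a^{-1}\in G$ when $|a|<\eta$. The group laws hold on $B(\oo,s_1)$ by~\eqref{e:action}, hence in $G$. Restriction to $B(\oo,s_1)$ is injective on $G$, so it is an embedding on each compact set $\{|a|\leq t\}$. Thus convergence in $G$ can be tested on $B(\oo,s_1)$, and the operations are continuous. This proves Claim~\ref{c:localgroup}.

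\begin{claim}\label{c:Glie}
$G$ is locally isomorphic to a Lie group.
\end{claim}

Let $C$ be a compact subgroup contained in $\{|a|<\eta\}$, and put $A=C\oo$. This compact set is $C$-invariant and has diameter less than $\eta$. If $g\in P_{r_2}(\oo,y)$ induces an element of $C$, then both its domain and its image contain $W(A,11)$. Hence $g$ restricts to an element of $K(A)$. By~\eqref{e:action} and Claim~\ref{c:extend}(b), restriction to $B(A,s_1)$ is a continuous injective homomorphism from $C$ to the Lie group of Lemma~\ref{l:lie}. So $C$ is a Lie group, and Theorem~\ref{t:H5} proves Claim~\ref{c:Glie}.

The set $K=\{a\in G\mid a\oo=\oo\}$ is a compact Lie group, being a quotient of $\Lambda_{r_2}$. It acts on $G$ by right multiplication. The map $G\to B(\oo,2\eta)$, $a\mapsto a\oo$, is surjective by (P2) and proper by (P3), and its fibers are the cosets $aK$. It is therefore the orbit map of this action, and so it is open. Thus $Y$ is modeled near $\oo$ on the local coset space $G/K$.

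Explicitly, write $\mathfrak g=\mathfrak k\oplus\mathfrak m$, where $\mathfrak g$ and $\mathfrak k$ are the Lie algebras of $G$ and $K$. The map $(\xi,\kappa)\mapsto\exp\xi\exp\kappa$ gives coordinates $\mathfrak m\times\mathfrak k$ near $1$. Hence
\[
\chi(\xi)=\exp(\xi)\,\oo
\]
is a homeomorphism from a small ball in $\mathfrak m$ onto an open neighborhood $V\subset B(\oo,\eta)$ of $\oo$. In this chart the local action of $G$ is smooth near $(1,\oo)$. We take the ball so small that each $\exp\xi$ is a diffeomorphism near $\oo$.

Conjugation by $k\in K$ is a continuous local automorphism of $G$, hence smooth. Since $k(a\oo)=(kak^{-1})\oo$, the map $k$ is smooth near $\oo$, and the derivatives form a continuous representation of $K$ on $T_{\oo}V=\mathfrak g/\mathfrak k$. Choose a $K$-invariant inner product there, and transport it to $\chi(\xi)$ by $\exp\xi$. This defines a smooth Riemannian metric on $V$.

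Suppose that $f\in P_{r_1}(z,z')$, where $z=\chi(\xi)$ and $z'=\chi(\xi')$. Let $\exp\xi$ and $\exp\xi'$ be induced by $h$ and $h'$. By Claim~\ref{c:extend}(a), the map $h'^{-1}fh\in P_{r_1}(\oo,\oo)$ induces some $k\in K$. Near $z$ we then have
\begin{equation}\label{e:factor}
\bar f=\exp(\xi')\circ k\circ\exp(\xi)^{-1}.
\end{equation}
So $\bar f$ is smooth near $z$, and its derivative at $z$ is an isometry.

For each $y\in B(\oo,1)$, choose $g_y\in P_{12}(\oo,y)$ and transport the Riemannian structure of $V$ by $\bar g_y$. If $\bar g_yz=\bar g_{y'}z'$ with $z,z'\in V$, then $g_{y'}^{-1}g_y$ restricts to an element of $P_{r_1}(z,z')$ by (P1). By~\eqref{e:factor}, the transported structures agree on overlaps. If $f\in P_{12}(y,y')$, the same argument applied to $g_{y'}^{-1}fg_y$ shows that $\bar f$ is a Riemannian isometry near $y$.

Finally, let $D\subset B(\oo,1)$ be a closed coordinate disk. The compact group $P_{12}(\oo,\oo)$ acts freely on the compact space $\bigcup_{y\in D}P_{12}(\oo,y)$, with orbit space $D$. Let $y\mapsto h_y$ be a section, given by Lemma~\ref{l:section}. Then $(y,x)\mapsto h_yx$ is a continuous bijection $D\times[o]\to\pi^{-1}(D)$ between compact spaces, hence a trivialization. The group $P_{12}(\oo,\oo)$ is transitive on $[o]$ by~\eqref{e:normal} and (P2).
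\end{proof}

\subsection{Main results}\label{s:main}
We can now prove the Gleason--Yamabe theorem for partial isometries.

\begin{theorem}\label{t:GY}
Let $Z$ be a locally compact, locally homogeneous metric space, let $o\in Z$, and let $R>0$. There is an arbitrarily small open neighborhood $T$ of $o$ with a Riemannian tower that has the following property: if a partial isometry $g$ has reach $R$ at some $x\in T$ with $gx\in T$, then its restriction to $T\cap g^{-1}(T)$ descends to the tower.

If $Z$ is finite-dimensional then, for large $j$, the fibers of $\pi_j$ are all points or all Cantor sets. If $Z$ is also locally connected, they are points.
\end{theorem}
\begin{proof}
Rescale the metric so that \eqref{e:normal} holds, $R\geq100$, and $B(o,1)$ lies in a prescribed neighborhood of $o$. Carry out the construction of Section~\ref{s:quotient} with one group $L$, a sequence $\delta_j\to0$, and a decreasing sequence of subgroups $N_j$. We obtain projections $\pi_j$ whose classes decrease with $j$ and have diameter at most $2\delta_j$. Put
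\[
T=\pi_1^{-1}\bigl(B(\pi_1o,1/4)\bigr)\subset B(o,1/2),\qquad Y_j=\pi_j(T).
\]
The set $T$ is a union of classes for every $j$, and $Y_j$ is an open subset of $B(\pi_jo,1)$ by~\eqref{e:close}. By Proposition~\ref{p:manifold}, we have a Riemannian tower. A map $g$ as in the statement has reach $99$ at every point of $T$. So it descends, by Lemma~\ref{l:classes}(ii), (P2) and Proposition~\ref{p:manifold}.

All fibers of $\pi_j$ are isometric to the fiber $F_j$ through $o$. Suppose that $Z$ is finite-dimensional. Local sections of $\pi_j$ embed disks of dimension $\dim Y_j$ in $Z$, and also in $Y_k$ for $k\geq j$. So the dimensions of the $Y_j$ are bounded and non-decreasing. Fix $j$ beyond which they are constant, and let $k\geq j$.

Through every point of $\pi_k(F_j)$ there is a continuous local section of $Y_k\to Y_j$. Its image is open by invariance of domain, and it meets $\pi_k(F_j)$ only once. Hence $\pi_k(F_j)$ is discrete. Since the maps $\pi_k$ separate points, $F_j$ is totally disconnected. The same holds for all larger $j$. Being compact and homogeneous, each such $F_j$ is finite or a Cantor set. If one of them is finite, then $F_k=\{o\}$ for large $k$. If $Z$ is locally connected, then so is $F_j$ by local triviality, and therefore $F_j$ is finite.
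\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:limit}]
Given $o\in Z$, take $d$, $U$ and $R$ from Lemma~\ref{l:isometrize}. The space $Z=Z_o$ is locally homogeneous, so Theorem~\ref{t:GY} provides a neighborhood $T\subset U$ with a Riemannian tower. By Lemma~\ref{l:isometrize}(ii), every germ of $\cG|_T$ is represented by an element of $\cG|_T$ that descends.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:metric}]
Suppose first that $Z$ is locally contractible. The fiber $F_1$ in Theorem~\ref{t:GY} is a retract of an open subset of $Z$, so it is locally contractible too. A locally contractible homogeneous space of a compact group is a manifold~\cite{HK}. Hence $Z$ is locally Euclidean, and it suffices to treat the case where $Z$ is locally connected and finite-dimensional.

By Theorem~\ref{t:GY}, the classes in Section~\ref{s:quotient} can then be taken to be points. The proof of Proposition~\ref{p:manifold} gives a local Lie group $G$ of partial isometries of $Z$, and a chart $\chi$ onto a neighborhood $V$ of $o$. It remains to deal with partial isometries of arbitrarily small reach.

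Repeat the construction for the metric $d/\lambda$, where $0<12\lambda<s_1$. This gives a local Lie group $G_\lambda$ and a chart $\chi_\lambda$. Restriction of maps is a continuous local homomorphism $G\to G_\lambda$, so it is smooth. Hence $\chi_\lambda^{-1}\chi$ is smooth near $0$. It has constant rank there, because it is equivariant for the locally transitive action of $G$. A homeomorphism of constant rank is a diffeomorphism, so the two charts are compatible near $o$.

By Proposition~\ref{p:manifold}, the partial isometries of $(Z,d)$ that fix $o$ and have reach $12\lambda$ at $o$ are therefore smooth near $o$ in the chart $\chi$, and their derivatives preserve an inner product on $T_oV$. The vector space of symmetric bilinear forms preserved by these derivatives shrinks as $\lambda\to0$, so it stabilizes. Thus one inner product is preserved by all partial isometries that fix $o$. Use it to define the Riemannian metric on $V$, as in Proposition~\ref{p:manifold}.

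If a partial isometry $g$ sends $\chi(\xi)$ to $\chi(\xi')$, then $\exp(\xi')^{-1}\circ g\circ\exp(\xi)$ fixes $o$. So every partial isometry between open subsets of $V$ is a Riemannian isometry. By local homogeneity, the structure of $V$ can now be transported consistently to all of $Z$.
\end{proof}

\section{Foliated dynamics}\label{s:foliated}

\subsection{The dichotomy}
\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\cG$ be the holonomy pseudogroup, acting on $Z$. It is compactly generated, and $Z$ is locally connected and finite-dimensional because $X$ is. In the minimal case, (i) and (ii) are equivalent by Theorem~\ref{t:BL}.

Suppose that $X$ is equicontinuous and has a dense leaf. Apply Lemma~\ref{l:isometrize} at a point with dense orbit. It gives a locally homogeneous metric on $Z$ for which every element of $\cG$ is locally a partial isometry. By Theorem~\ref{t:metric}, $X$ is Riemannian.

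Conversely, if $X$ is Riemannian, the elements of $\cG$ that preserve the Riemannian distance form a generating pseudo$*$group. So $X$ is equicontinuous.
\end{proof}

\subsection{Simply connected manifolds}
The following argument is the usual one for Riemannian foliations. We include it because our foliations need not be smooth.

\begin{proof}[Proof of Corollary~\ref{c:simply}]
Let $X$ be the foliated manifold, and suppose that it is not sensitive. By the previous proof, the holonomy pseudogroup acts by local isometries on a locally homogeneous Riemannian manifold $Z$. The germs of Killing fields at a point span the tangent space, since the local Lie group $G$ is locally transitive. They form a finite-dimensional Lie algebra whose dimension does not depend on the point. A Killing field on a connected open set is determined by any of its germs, so these algebras form a locally constant sheaf on $Z$.

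The pullbacks of this sheaf to the foliated charts glue to a locally constant sheaf on $X$, which is constant because $X$ is simply connected. Thus every germ extends to a holonomy-invariant Killing field on $Z$. Let $\mathfrak h$ be the Lie algebra of these fields. By minimality, a non-zero element of $\mathfrak h$ vanishes nowhere. So evaluation $\mathfrak h\to T_zZ$ is an isomorphism for every $z$.

Let $H$ be a connected Lie group with Lie algebra $\mathfrak h$. Near every point of $Z$ there is a local diffeomorphism to $H$ that carries the elements of $\mathfrak h$ to the corresponding left-invariant fields. Its germ is unique up to left translation, and holonomy maps preserve this family of germs. Using simple connectivity again, we obtain a continuous open map $X\to H$ that is constant on leaves. A dense leaf forces this map to be constant. Hence $\dim Z=\dim H=0$, the leaves are open, and $X$ is a single leaf.
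\end{proof}

\subsection{Leaf closures}
We use the Hilbert--Smith conjecture in dimension $q$ in the following form: a compact group that acts effectively on a connected $q$-manifold is a Lie group. This holds for $q\leq2$ by~\cite{MZ} and for $q=3$ by~\cite{Pardon}.

\begin{proof}[Proof of Corollary~\ref{c:closures}]
The holonomy pseudogroup acts on a $q$-manifold $Z$. Fix $o\in Z$, and take $d$, $U$ and $R$ from Lemma~\ref{l:isometrize}. The orbit closure $Z_o$ is minimal. As $o$ is arbitrary, the leaf closures form a partition.

Apply Theorem~\ref{t:GY} to $Z_o$, with $T\subset U\cap B(o,R/4)$, and let $F$ be the fiber of $\pi_j$ through $o$ for a large $j$. By local homogeneity, $Z_o$ is everywhere locally the product of a Euclidean space and $F$, where $F$ is a point or a Cantor set. If $F$ is a point, the leaf closure is a topological manifold, and it is Riemannian by Theorem~\ref{t:main}.

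Assume now the Hilbert--Smith conjecture in dimension $q$. For $x\in F$, let $g$ be the partial isometry of $Z$ given by Lemma~\ref{l:isometrize}(iii). Its restriction to $Z_o$ has reach $R$ at $o$ and sends $o$ to $x$, so $gF=F$ by Theorem~\ref{t:GY}. Hence the compact group $\Iso(F,R/2)$, formed in $Z$, is transitive on $F$. Consider the component of the manifold $B(F,R/2)$ that contains $o$. Its stabilizer is an open subgroup, so it has finite index, and it acts on this component through a compact Lie group. Therefore $F$ is a finite union of compact manifolds. Being totally disconnected, it is finite, and so it is a point.
\end{proof}

\end{document}
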